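\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}

\title[The rationality of conic bundles]{A Leray-Serre argument for quantum cohomology and the rationality of conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We filter the quantum cohomology of a standard conic bundle $X\to S$ over a rational surface by the degree of curves in the base. The curves in the fibers split the ring into two factors. We show that no horizontal curve or bulk deformation splits one of these factors further when $2K_S+\Delta$ is nef, where $\Delta$ is the discriminant. With Iritani's blow-up formula, this proves Shokurov's conjecture that $X$ is irrational whenever $|2K_S+\Delta|\neq\emptyset$, and it completes the rationality criterion for conic bundle threefolds. If in addition $b_3(X)\neq 0$, we show that $X\times\PP^1$ is irrational.
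\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The minimal model program reduces the rationality problem for complex threefolds to the study of Fano varieties and of fibrations with Fano fibers. The fibrations with one-dimensional fibers are the conic bundles, and each of these is birational to one of the following kind \cite{Sar82}. All varieties in this paper are complex and projective.

\begin{definition}
A \emph{standard conic bundle} is a flat morphism $\pi:X\to S$ from a smooth threefold to a smooth surface, such that the fibers are plane conics, $-K_X$ is relatively ample, and the Picard numbers satisfy $\rho(X)=\rho(S)+1$. The \emph{discriminant} $\Delta\subset S$ is the curve over which the fibers are singular.
\end{definition}

If $X$ is stably rational then $S$ is rational, so we assume throughout that $S$ is a rational surface. Shokurov \cite{Sho} conjectured that
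\begin{equation}\label{conjecture}
X\text{ is rational}\quad\Longrightarrow\quad |2K_S+\Delta|=\emptyset .
\end{equation}
Iskovskikh \cite{Isk} recast this as a rationality criterion and related it to a classical conjecture of Kantor on congruences of rational curves in $\PP^3$. Prokhorov's survey \cite{Pro} gives the history.

The known approaches each cover a part of \eqref{conjecture}. Sarkisov \cite{Sar80,Sar82} proved irrationality under the stronger hypothesis $|4K_S+\Delta|\neq\emptyset$. Shokurov \cite{Sho}, following Beauville \cite{Bea}, proved the conjecture when $S$ is $\PP^2$ or a Hirzebruch surface $\mathbb{F}_n$, using the criterion of Clemens-Griffiths \cite{CG}. Artin-Mumford \cite{AM} give an obstruction when $\Delta$ is disconnected. Hassett-Kresch-Tschinkel \cite{HKT} disprove stable rationality for very general members of many families. To our knowledge the general case has remained open. We prove it, together with a statement about one stabilization.

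\begin{theorem}\label{main}
Let $\pi:X\to S$ be a standard conic bundle with $|2K_S+\Delta|\neq\emptyset$. Then,
\begin{enumerate}
\item $X$ is not rational, and
\item if $b_3(X)\neq 0$, or equivalently $(K_S+\Delta)\cdot\Delta\neq0$, then $X\times\PP^1$ is not rational.
\end{enumerate}
\end{theorem}

Combining the first part with the known results over $\PP^2$ and $\mathbb{F}_n$, we get the full criterion.

\begin{corollary}\label{criterion}
A standard conic bundle $X\to S$ is rational if and only if $|2K_S+\Delta|=\emptyset$ and the intermediate Jacobian $J(X)$ is a product of Jacobians of curves, as a principally polarized abelian variety. The second condition follows from the first unless $p_a(\Delta)=6$.
\end{corollary}

The obstruction that we use is due to Katzarkov-Kontsevich-Pantev-Yu \cite{KKPY} and rests on Iritani's blow-up formula \cite{Iri}; see Cai \cite{Cai} for another application to threefolds. At a generic parameter, the big quantum cohomology of a variety is a product of local algebras, which we call \emph{blocks}. These underlie the atoms of \cite{KKPY}. The \emph{size} of a block is the dimension of its even part, and every block of a rational threefold has size at most $2$. The difficulty is to produce a larger block on an arbitrary conic bundle, whose Gromov-Witten invariants we cannot compute.

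For this we borrow the main idea of Schultz \cite{Sch}, who studies Lagrangian Floer theory in a symplectic fibration with monotone fibers. He uses separate Novikov variables for the fiber and the base, and filters by base energy. The leading part of the theory then involves only curves in the fibers, and a vanishing statement at that level passes to the total space. We apply the same filtration to holomorphic spheres, in a fibration with singular fibers. The quantity that vanishes will be the difference between eigenvalues of a quantum multiplication operator.

Let $h=-K_{X/S}$, let $q$ be the Novikov variable of a line in a fiber, and let $\star_0$ be the product that counts only curves in the fibers.

\begin{theorem}\label{intro2}
Let $\pi:X\to S$ be a standard conic bundle with $\Delta\neq\emptyset$.
\begin{enumerate}
\item (Proposition \ref{firstpage}: Vertical product) There is a class $\gamma\in H^4(S)$ such that
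$$(h-2q)\star_0(h+2q+\tfrac12\Delta)=\gamma .$$
Hence the even vertical algebra is a product of two copies of $H^*(S)[q^{\pm1}]$.
\item (Theorem \ref{nosplit}: No further splitting) If $2K_S+\Delta$ is nef, then the factor on which $h$ has eigenvalue $-2q$ deforms to a single block of size $\rho(S)+2$. The odd part of this block is all of $H^3(X)$, and the even part acts on it by scalars.
\end{enumerate}
\end{theorem}

On the factor in question, $c_1(X)$ acts by $-2q-(K_S+\frac12\Delta)$ up to a class of top degree. This is how Shokurov's divisor enters. We show that the centered power sums of the eigenvalues of the Euler operator satisfy a linear differential equation. Its leading term with respect to base degree has no non-zero solution when $K_S+\frac12\Delta$ is nef.

\begin{remark}
Quantum products that count only vertical curves go back to Astashkevich-Sadov \cite{AS}, and Iritani-Koto \cite{IK} decompose the quantum cohomology of projective bundles. The fact that a variety with nef canonical class has a single block is observed in \cite{KKPY}. Theorem \ref{intro2} is an analogue for a factor that we do not identify with the quantum cohomology of any variety. We think of this factor as the counterpart of Kuznetsov's Clifford algebra component of the derived category \cite{Kuz}, but no categories are used in the proof.
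\end{remark}

\subsection{Example: Halphen surfaces and Verra threefolds}
Let $S$ be a Halphen surface of index two, that is, a blow-up of $\PP^2$ at nine points on which $|-2K_S|$ is an elliptic pencil with a double fiber. Choose a smooth member $\Delta$ of the pencil and a connected \'etale double cover of $\Delta$. These data define a standard conic bundle $X$ by Theorem \ref{existence}. Here $\Delta$ is connected, $b_3(X)=0$, and $|4K_S+\Delta|=|2K_S|=\emptyset$. Thus the criteria of Artin-Mumford, Clemens-Griffiths and Sarkisov do not apply.

\begin{proposition}\label{examples}
The threefold $X$ above is not rational. If $V\subset\PP^2\times\PP^2$ is any smooth divisor of bidegree $(2,2)$, then $V\times\PP^1$ is not rational.
\end{proposition}

The proof is at the end of section \ref{invariance}.

\subsection{Outline}
In section \ref{conic} we reduce to the case where $2K_S+\Delta$ is nef.\\
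Section \ref{qh} reviews quantum cohomology and the decomposition theorems that we quote.\\
In section \ref{vertical} we introduce the coefficient ring and count vertical curves.\\
Section \ref{ls} contains the vanishing criterion and the proof that the block does not split.\\
We deduce the results on rationality in section \ref{invariance}.

\section{Conic bundles}\label{conic}

The material in this section is known; see \cite{Pro}, and Chan-Ingalls \cite{CI} for the corresponding minimal model program for orders. We include the arguments in the form that we need. Write
$$M:=2K_S+\Delta .$$

\begin{theorem}[{\cite{AM}, \cite{Sar82}, \cite[section 3]{Pro}}]\label{existence}
Let $S$ be a smooth rational surface.
\begin{enumerate}
\item The discriminant of a standard conic bundle over $S$ is a reduced nodal curve. The fibers over its smooth points are pairs of distinct lines, and the fibers over its nodes are double lines.
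\item The lines in the fibers define a connected double cover of the normalization of each component of $\Delta$, branched exactly at the points lying over nodes of $\Delta$.
\item Every reduced nodal curve with such covers comes from a standard conic bundle.
\item A conic over $\C(S)$ is determined by the residues of its Brauer class along the curves of $S$. For the generic fiber of a standard conic bundle, the non-trivial residues are the covers in (2).
\end{enumerate}
\end{theorem}

Let $A=H^*(S,\C)$, which we identify with its pullback to $X$, and let $h=c_1(X)-\pi^*c_1(S)$.

\begin{lemma}\label{topology}
We have $H^{ev}(X,\C)=A\oplus hA$, and the odd cohomology is $H^3(X,\C)=H^{2,1}\oplus H^{1,2}$. Moreover,
$$b_3(X)=-\chi(\Delta^\circ)=(K_S+\Delta)\cdot\Delta,$$
where $\Delta^\circ$ is the smooth locus of $\Delta$. Finally, $h^2=-\frac12\Delta\, h+\gamma$ for some $\gamma\in H^4(S)$.
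\end{lemma}

\begin{proof}
Since $R\pi_*\mathcal{O}_X=\mathcal{O}_S$, we have $h^{i,0}(X)=0$ for $i>0$. Thus $b_1=b_5=0$ and $b_2=b_4=\rho(S)+1$, so that $\dim H^{ev}(X)=2\dim A$. The sum $A+hA$ is direct because $\pi_*(a+hb)=2b$.

A pair of lines has Euler characteristic $3$, and the other fibers have Euler characteristic $2$. Hence $\chi(X)=2\chi(S)+\chi(\Delta^\circ)$. This and adjunction give the formula for $b_3$.

Over a general very ample curve $C\subset S$, the surface $\pi^{-1}(C)$ is a $\PP^1$-bundle blown up at $\Delta\cdot C$ points. Its relative canonical class therefore has square $-\Delta\cdot C$. It follows that $\pi_*h^2=-\Delta$, which is the last claim.
\end{proof}

\begin{proposition}\label{mmp}
Every standard conic bundle $X\to S$ is birational to a standard conic bundle $X'\to S'$ with $b_3(X')=b_3(X)$, such that
\begin{enumerate}
\item if $|M|\neq\emptyset$, then $M'=2K_{S'}+\Delta'$ is nef and $\Delta'\neq\emptyset$, and
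\item if $|M|=\emptyset$, then either $S'=\PP^2$ and $\deg\Delta'\leq5$, or $S'=\mathbb{F}_n$ and $\Delta'\cdot f\leq 3$ for the fiber $f$ of a ruling.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $E$ is an irreducible curve with $M\cdot E<0$ and $E^2<0$. If $E\not\subset\Delta$, then $K_S\cdot E<0$. So $E$ is a $(-1)$-curve and $\Delta\cdot E\leq 1$. If $E\subset\Delta$, then
$$0>M\cdot E=4p_a(E)-4+(\Delta-E)\cdot E-E^2,$$
so $E$ is smooth and rational. Its double cover is connected, and hence has at least two branch points. This forces $(\Delta-E)\cdot E=2$ and $E^2=-1$.

In either case let $\sigma:S\to S_1$ contract $E$, and put $\Delta_1=\sigma_*\Delta$. In the first case $\Delta_1\cong\Delta$. In the second case $\Delta_1$ has an ordinary node at $\sigma(E)$, and the covers are branched at both points above it. By Theorem \ref{existence}, there is a standard conic bundle $X_1\to S_1$ with these covers, and it has the same generic fiber as $X$.

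The curve $\Delta^\circ$ either is unchanged or loses a copy of $\C^*$, so $b_3(X_1)=b_3(X)$. We have $M=\sigma^*M_1-(M\cdot E)E$, so $|M|$ is empty if and only if $|M_1|$ is.

After finitely many steps we reach $X'\to S'$ with no such curve $E$. Suppose that $M'$ is not nef. The cone theorem for the klt pair $(S',\frac12\Delta')$ then gives an extremal contraction of fiber type. This yields one of the two cases in (2), and $|M'|=\emptyset$ because $M'$ is negative on a moving curve.

Suppose instead that $M'$ is nef. Then $\Delta'\neq\emptyset$, as $S'$ is rational. The divisor $K_{S'}-M'=-\frac12(M'+\Delta')$ has negative degree on an ample class, so $h^2(M')=0$. Riemann-Roch gives
$$h^0(M')\geq 1+\tfrac14M'\cdot(M'+\Delta')\geq1 .$$
The two outcomes therefore correspond to $|M|=\emptyset$ and $|M|\neq\emptyset$.
\end{proof}

\section{Quantum cohomology}\label{qh}

Let $Y$ be a smooth projective variety. Choose a homogeneous basis $\{\phi_i\}$ of $H^{ev}(Y,\C)$, with $\phi_i$ of real degree $2|\phi_i|$, and let $\tau=\sum\tau^i\phi_i$. The big quantum product on $H^*(Y,\C)$ is defined by
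$$(x\star y,w)=\sum_{d}\sum_{m\geq0}\frac{Q^d}{m!}\,\langle x,y,w,\underbrace{\tau,\dots,\tau}_{m}\rangle_d .$$
Here $(\cdot,\cdot)$ is the Poincar\'e pairing, the brackets are genus zero Gromov-Witten invariants, and $d$ runs over effective curve classes modulo torsion. The product is associative and supercommutative \cite{Man}. Its structure constants lie in the integral domain $\C[[Q^d]][[\tau]]$.

The \emph{Euler element} is
$$\E=c_1(Y)+\sum_i(1-|\phi_i|)\tau^i\phi_i .$$
Let $\mu$ act on $H^j(Y)$ by $\frac12(j-\dim Y)$. We identify an even class $W=\sum W^i\phi_i$, whose coefficients may be functions, with the derivation $\partial_W=\sum W^i\partial/\partial\tau^i$. Flatness of the quantum connection \cite{Dub}, \cite[section 2.2]{IK} gives the identity of matrices
\begin{equation}\label{flat}
\partial_W(\E\star)=(W\star)+[W\star,\mu].
\end{equation}

Let $\Bbbk_Y$ be the field generated over $\C$ by the structure constants, and let $QH(Y)$ be $H^*(Y)\otimes\Bbbk_Y$ with the product $\star$. Over an algebraically closed extension of $\Bbbk_Y$, the primitive idempotents split $QH(Y)$ into local superalgebras.

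\begin{definition}
These local factors are the \emph{blocks} of $Y$. The \emph{size} of a block is the dimension of its even part. A \emph{Prym block} is a block of size at least $3$ whose odd part is non-zero, and whose even part acts on the odd part by scalars.
\end{definition}

These notions do not depend on the algebraically closed extension. We quote two decomposition theorems.

\begin{theorem}[{\cite[Theorem 1.1, Corollary 1.2]{Iri}, \cite[Corollary 1.8]{IK}}]\label{decomposition}
\leavevmode
\begin{enumerate}
\item Let $\widetilde Y$ be the blow-up of $Y$ along a smooth connected subvariety $Z$ of codimension $r\geq2$. The blocks of $\widetilde Y$ are the blocks of $Y$ together with $r-1$ copies of the blocks of $Z$.
\item Let $P\to Y$ be the projectivization of a vector bundle of rank $r$. The blocks of $P$ are $r$ copies of the blocks of $Y$.
\end{enumerate}
\end{theorem}

The precise meaning of (1) is that there is an isomorphism of superalgebras
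$$QH(\widetilde Y)_L\cong QH(Y)_L\times\prod_{j=1}^{r-1}QH(Z)_L$$
over an algebraically closed field $L$. The coefficient field of each algebra is embedded in $L$, with one embedding of $\Bbbk_Z$ for each $j$. The meaning of (2) is similar.

\begin{remark}
In \cite{Iri,IK} the isomorphisms are stated after a monomial substitution of Novikov variables and a formal invertible change of the variables $\tau$. These substitutions do give embeddings of fields. Indeed, by the divisor and dimension axioms, a polynomial in the structure constants has the form $\sum_dQ^de^{\tau_2\cdot d}P_d(\tau)$, where $\tau_2$ is the degree two part of $\tau$ and each $P_d$ is a polynomial. If it is non-zero, then its terms of least Novikov degree form a non-zero exponential polynomial, and this stays non-zero under a formal change of coordinates. See also \cite[sections 4 and 5]{KKPY}.
\end{remark}

\begin{lemma}\label{small}
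The blocks of $\PP^n$ have size $1$. The blocks of a point or a curve have size at most $2$. No smooth projective variety of dimension at most $2$ has a Prym block.
\end{lemma}

\begin{proof}
The ring $QH(\PP^n)$ is semisimple because its specialization at $\tau=0$ is. The even cohomology of a point or a curve has dimension at most $2$.

By Theorem \ref{decomposition} and the classification of surfaces, it remains to treat a surface $Z$ with $K_Z$ nef. The dimension axiom and the fundamental class axiom show that every component of $x\star y$ has degree at least $\deg x+\deg y$. So the classes of positive degree form a nilpotent ideal, and $QH(Z)$ is a single block. Suppose that its odd part is non-zero, and let $\omega$ be an ample class. The operator $\omega\star$ is nilpotent on $H^{odd}(Z)$. It is non-zero there by the hard Lefschetz theorem, so it is not a scalar.
\end{proof}

\section{Vertical curves}\label{vertical}

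In this section and the next, $\pi:X\to S$ is a standard conic bundle with $\Delta\neq\emptyset$. Write $H=H^{ev}(X,\C)$ and
$$s=\dim A=\rho(S)+2 .$$
As a basis of $H$ we take $1$, a basis $D_1,\dots,D_{\rho(S)}$ of $H^2(S)$, the point class $p\in H^4(S)$, and the products of these classes with $h$. Let $t$ be the coordinate $\tau^i$ that belongs to $p$.

\subsection{The coefficient ring}
By Lemma \ref{topology}, a curve class $d$ is determined by $\beta=\pi_*d$ and $c_1(X)\cdot d$. We therefore write
$$Q^d=Q^\beta q^{\,c_1(X)\cdot d}.$$
The effective classes with $\beta=0$ are the multiples of the class $\ell$ of a line in a fiber, and $c_1(X)\cdot\ell=h\cdot\ell=1$.

In a given structure constant, the dimension axiom determines the power of $q$ that accompanies a monomial $Q^\beta\tau^m$. So the structure constants lie in the integral domain
$$R:=\C[q^{\pm1}][[Q^\beta]][[\tau]],$$
where $\beta$ runs over the effective divisor classes on $S$, including $0$. Products of structure constants are given by the same finite sums here as in section \ref{qh}. Hence we may compute blocks over the algebraic closure $\K$ of the fraction field of $R$.

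Fix an ample divisor on $S$, and call its degree on $\beta$ the \emph{base degree} of $Q^\beta$. The ring $R$ is complete for the filtration by base degree plus degree in $\tau$. Let $\mathfrak m$ be the ideal of elements of positive order, so that $R/\mathfrak m=\C[q^{\pm1}]$. The \emph{vertical product} $\star_0$ is the reduction of $\star$ modulo $\mathfrak m$.

The \emph{slice} is the locus $\tau=tp$, on which all the other coordinates $\tau^i$ vanish. Put
$$R_0:=\C[q^{\pm1}][t][[Q^\beta]].$$
The coefficient of each $Q^\beta$ in an element of $R_0$ is a \emph{polynomial} in $t$.

\begin{lemma}\label{slice}
We have $a\star_0x=a\cup x$ for $a\in A$ and $x\in H^*(X)$. On the slice, the structure constants of $\star$ lie in $R_0$, and their terms of base degree zero are the structure constants of $\star_0$.
\end{lemma}

\begin{proof}
If $d\neq0$ and $\pi_*d=0$, then all the maps $\pi\circ\ev_i$ on the moduli space of stable maps agree. So for $a\in A$,
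$$\langle a,x_1,x_2,\dots\rangle_d=\langle 1,a\cup x_1,x_2,\dots\rangle_d=0 .$$
This proves the first claim, and shows that the terms of base degree zero do not depend on $t$.

If $\pi_*d=\beta\neq0$, then the image in $S$ of a stable map of class $d$ is the support of a member of the linear system $|\beta|$. No member passes through more than $\dim|\beta|$ general points. Hence an invariant with more than $\dim|\beta|$ insertions of $p$ vanishes.
\end{proof}

\subsection{The vertical product}
Let $\widetilde\Delta$ be the disjoint union of the covers in Theorem \ref{existence}. Let $\mathcal L\to\widetilde\Delta$ be the family of lines that it parametrizes, with its natural map to $X$.

\begin{lemma}\label{lines}
The push-forwards under evaluation of the virtual classes of $\overline{\mathcal M}_{0,1}(X,\ell)$ and $\overline{\mathcal M}_{0,2}(X,\ell)$ are the images of $[\mathcal L]$ and $[\mathcal L\times_{\widetilde\Delta}\mathcal L]$. The image of $[\mathcal L]$ is Poincar\'e dual to $\pi^*\Delta$. Moreover, $\langle[\mathrm{pt}]\rangle_{2\ell}=1$.
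\end{lemma}

\begin{proof}
An unpointed stable map of class $\ell$ is an embedded line in a fiber. The moduli space is thus quasi-finite over $\Delta$, and it has the expected dimension $1$. A line over a smooth point of $\Delta$ is a $(-1)$-curve in the preimage of a curve germ transverse to $\Delta$. Its normal bundle in $X$ is therefore an extension of $\mathcal O$ by $\mathcal O(-1)$, and the line is unobstructed. So each one-dimensional component appears in the virtual class with multiplicity one. The map from $\mathcal L$ to the reduced divisor $\pi^*\Delta$ is birational. This gives the first two claims.

The only stable map of class $2\ell$ through a general point is the smooth fiber, whose normal bundle is trivial.
\end{proof}

\begin{proposition}\label{firstpage}
We have $(h-2q)\star_0(h+2q+\frac12\Delta)=\gamma$. There is an idempotent $e_0\in H[q^{\pm1}]$ for $\star_0$ with the following properties:
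\begin{enumerate}
\item The map $(a,b)\mapsto e_0\star_0a+(1-e_0)\star_0b$ is an isomorphism of algebras from $A[q^{\pm1}]\times A[q^{\pm1}]$ to $H[q^{\pm1}]$,
\item $e_0\star_0c_1(X)=e_0\star_0\big(-2q-\tfrac12M-\tfrac{\gamma}{4q}\big)$, and
\item $e_0$ acts as the identity on $H^3(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For degree reasons, only the classes $0$, $\ell$ and $2\ell$ contribute to $h\star_0h$. By the divisor axiom and Lemmas \ref{topology} and \ref{lines},
$$h\star_0h=\big(-\tfrac12\Delta\,h+\gamma\big)+q\Delta+4q^2 .$$
This is the stated relation. Since $\gamma$ is killed by all classes of positive degree in $A$, we can rewrite it as $(h-h_+)\star_0(h-h_-)=0$, where
$$h_+=2q+\frac{\gamma}{4q},\qquad h_-=-2q-\frac{\Delta}{2}-\frac{\gamma}{4q}.$$
The difference $h_+-h_-$ is a unit of $A[q^{\pm1}]$. Put $e_0=(h_+-h)/(h_+-h_-)$. Then (1) is the Chinese remainder theorem, and (2) follows from $e_0\star_0h=e_0\star_0h_-$ and $c_1(X)=h-K_S$.

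Since $H^5(X)=0$, the classes of positive degree in $A$ act by zero on $H^3(X)$. By the dimension axiom, $h\star_0$ acts there as $qG$ for a constant matrix $G$, and the relation gives $G^2=4$. Let $\Phi:H^3(X)\to H^1(\widetilde\Delta)$ be pullback to $\mathcal L$ followed by integration over the fibers. By Lemma \ref{lines},
$$(G\alpha,\alpha')=\langle\alpha,\alpha'\rangle_\ell=\int_{\widetilde\Delta}\Phi(\alpha)\cup\Phi(\alpha').$$
The operator $G$ is real and preserves $H^{2,1}$, as it comes from an algebraic correspondence. Let $\alpha\in H^{2,1}$ be an eigenvector with eigenvalue $\lambda=\pm2$. The class $\alpha$ is primitive and $\Phi(\alpha)$ has type $(1,0)$. The Hodge-Riemann relations give
$$\sqrt{-1}\,(\alpha,\bar\alpha)<0,\qquad \lambda\sqrt{-1}\,(\alpha,\bar\alpha)=\sqrt{-1}\int_{\widetilde\Delta}\Phi(\alpha)\cup\overline{\Phi(\alpha)}\geq0 .$$
Hence $\lambda=-2$. So $G=-2$, and (3) follows.
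\end{proof}

\section{Leray-Serre for quantum cohomology}\label{ls}

We now restore the horizontal curves and the bulk variables. Since $R$ is complete, $e_0$ lifts to a unique idempotent $e\in H\otimes R$ for $\star$. The map
$$(a,b)\mapsto e\star a+(1-e)\star b$$
from $(A\otimes R)^2$ to $H\otimes R$ is invertible modulo $\mathfrak m$, so it is invertible. In particular,
\begin{equation}\label{free}
A\otimes R\to e\star(H\otimes R),\qquad a\mapsto e\star a,
\end{equation}
is an isomorphism of $R$-modules. Likewise $1-e$ acts on $H^3(X)\otimes R$ as an idempotent that vanishes modulo $\mathfrak m$, so $e$ acts there as the identity.

By Lemma \ref{slice}, we can also lift $e_0$ over $R_0$, using completeness with respect to base degree. By uniqueness, this lift is the restriction of $e$ to the slice. The analogue of \eqref{free} holds over $R_0$ for the same reason as before.

For $D\in H^2(S)$, let $\theta_D$ be the continuous derivation of $R$ with $\theta_DQ^\beta=(D\cdot\beta)Q^\beta$ that kills $q$ and $\tau$.

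\begin{definition}
An element $f\in R$ is \emph{admissible} if $\partial_Df=\theta_Df$ for all $D\in H^2(S)$, and the restriction of $f$ to the slice lies in $R_0$.
\end{definition}

\begin{lemma}\label{admissible}
The admissible elements form a $\C[q^{\pm1}]$-subalgebra of $R$. It contains the structure constants of $\star$ and the coefficients of $\E$ and $e$.
\end{lemma}

\begin{proof}
The first claim is clear. The structure constants are admissible by the divisor axiom and Lemma \ref{slice}. The coefficients of $\E$ are polynomials that involve neither the Novikov variables nor the divisor coordinates. The operator $\partial_D-\theta_D$, applied to coefficients, is a derivation of the commutative algebra $(H\otimes R,\star)$, so it kills every idempotent. We have already seen that $e$ is defined over $R_0$ on the slice.
\end{proof}

\subsection{Traces}
The derivations $\partial_W$ extend uniquely to $\K$. For an idempotent $\varepsilon\in H\otimes\K$ and $x\in H\otimes\K$, let $T_\varepsilon(x)$ be the trace of multiplication by $\varepsilon\star x$ on $H\otimes\K$. Powers of classes are taken with respect to $\star$. The next lemma is a version, for traces, of the fact that the eigenvalues of $\E\star$ are canonical coordinates in the semisimple case \cite{Dub}.

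\begin{lemma}\label{trace}
For $k\geq1$ we have $\partial_WT_\varepsilon(\E^k)=k\,T_\varepsilon(\E^{k-1}\star W)$.
\end{lemma}

\begin{proof}
Let $P$, $U$ and $C$ be the matrices of $\varepsilon\star$, $\E\star$ and $W\star$. They commute with each other. Differentiating $P^2=P$ shows that $\partial_WP$ exchanges the image and the kernel of $P$. Thus $\tr((\partial_WP)U^k)=0$. By \eqref{flat},
$$\partial_W\tr(PU^k)=k\tr\big(PU^{k-1}(C+[C,\mu])\big).$$
The commutator contributes nothing, because $C$ commutes with $PU^{k-1}$.
\end{proof}

Write $T=T_e$, so that $T(1)=s$. Define
$$u=\tfrac1s\,T(\E),\qquad N=e\star\E-ue .$$
Thus $u$ is the mean eigenvalue of $\E\star$ on our factor. We have $T(N)=0$, and Lemma \ref{trace} gives $\partial_Wu=T(W)/s$.

\begin{definition}\label{weight}
An element $f\in R$ has \emph{weight} $k$ if
\begin{enumerate}
\item $\partial_Wf=0$ for every $W\in H\otimes R$ with $e\star W\in R\,e$, and
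\item $\partial_Nf=kf$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{weights}
For $k\geq1$, the element $T(N^k)$ is admissible of weight $k$. The entries of the matrix $\nu$ of $N\star$ on $H^3(X)$ are admissible of weight $1$, and
\begin{equation}\label{odd}
\partial_W\nu=(W\star)|_{H^3(X)}-\tfrac1s\,T(W)\cdot\mathrm{Id}.
\end{equation}
\end{lemma}

\begin{proof}
Admissibility follows from Lemma \ref{admissible}. Expanding $T(N^k)=T((\E-u)^k)$ by the binomial theorem and using Lemma \ref{trace}, we get
$$\partial_WT(N^k)=k\,T\big((\E-u)^{k-1}\star(W-\tfrac1sT(W))\big).$$
If $e\star W=ce$ with $c\in R$, then $T(W)=sc$ and the right side vanishes. If $W=N$, then the right side is $kT(N^k)$.

On $H^3(X)$, which is the whole odd cohomology, $\mu$ is zero and $e$ is the identity. So $\nu$ is the matrix of $(\E-u)\star$, and \eqref{flat} gives \eqref{odd}. The right side of \eqref{odd} is $0$ if $e\star W=ce$, and it is $\nu$ if $W=N$.
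\end{proof}

\subsection{A vanishing criterion}

\begin{proposition}\label{vanishing}
Assume that $M=2K_S+\Delta$ is nef. If $f\in R$ is admissible of weight $k\geq1$, then $f=0$.
\end{proposition}

\begin{proof}
First we show that $f$ vanishes on the slice. By \eqref{free} there are unique $a_0,a_j,a\in R$ such that
$$e\star\E=e\star(a_0+V),\qquad V=\sum_ja_jD_j+ap .$$
Then $e\star(V-N)=(u-a_0)e$, so $\partial_Vf=\partial_Nf=kf$. Since $f$ is admissible, this reads
\begin{equation}\label{pde}
\sum_ja_j\,\theta_{D_j}f+a\,\frac{\partial f}{\partial t}=kf .
\end{equation}
The derivations in \eqref{pde} are tangent to the slice, so we may restrict the equation to it. There $f$, $a_j$ and $a$ lie in $R_0$, and $\E=c_1(X)-tp$. Write $\gamma=\gamma_0p$ with $\gamma_0\in\C$. By Lemma \ref{slice} and Proposition \ref{firstpage}(2), modulo terms of positive base degree we have
$$\sum_ja_jD_j\equiv-\tfrac12M,\qquad a\equiv-t-\frac{\gamma_0}{4q}.$$

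Suppose that the restriction of $f$ is non-zero. Choose $\beta$ of least base degree such that the coefficient $g\in\C[q^{\pm1}][t]$ of $Q^\beta$ is non-zero. The coefficient of $Q^\beta$ in \eqref{pde} is then
$$-\tfrac12(M\cdot\beta)\,g-\Big(t+\frac{\gamma_0}{4q}\Big)\frac{dg}{dt}=kg .$$
Comparing the highest powers of $t$, we find
$$k+\deg_tg+\tfrac12M\cdot\beta=0 .$$
This is impossible, since $k\geq1$, $\beta$ is effective or zero, and $M$ is nef.

Next we leave the slice. Let $I\subset R$ be the ideal generated by the coordinates $\tau^i$ other than $t$. We have shown that $f\in I$. For each $i$, use \eqref{free} to write
$$e\star\phi_i=e\star\Big(b_0+\sum_jb_jD_j+bp\Big),\qquad b_0,b_j,b\in R .$$
Condition (1) in Definition \ref{weight} and admissibility give
$$\frac{\partial f}{\partial\tau^i}=\sum_jb_j\,\theta_{D_j}f+b\,\frac{\partial f}{\partial t}.$$
Suppose that $f\in I^r$ with $r\geq1$. The derivations on the right preserve $I^r$, so every $\partial f/\partial\tau^i$ lies in $I^r$. Hence the part of $f$ that is homogeneous of degree $r$ in the generators of $I$ has zero derivative in each of them. That part vanishes, and $f\in I^{r+1}$. By induction, $f=0$.
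\end{proof}

\begin{theorem}\label{nosplit}
Assume that $2K_S+\Delta$ is nef. Then $e\star(H^*(X)\otimes\K)$ is a block of $X$ of size $\rho(S)+2$. Its odd part is $H^3(X)\otimes\K$, on which its even part acts by scalars. No block of $X$ has larger size.
\end{theorem}

\begin{proof}
By Lemma \ref{weights} and Proposition \ref{vanishing}, $T(N^k)=0$ for all $k\geq1$. So $N$ is nilpotent, and $u$ is the only eigenvalue of $\E\star$ on $e\star(H\otimes\K)$.

Let $\varepsilon$ be a non-zero idempotent in $e\star(H\otimes\K)$, and let $s'=T_\varepsilon(1)\geq1$ be its rank. Then $T_\varepsilon(\E)=s'u$. Lemma \ref{trace} gives
$$\tfrac1{s'}\,T_\varepsilon(W)=\partial_Wu=\tfrac1s\,T(W)$$
for all $W\in H$, and hence by linearity for all $W\in H\otimes\K$. Taking $W=\varepsilon$, we get $1=s'/s$. So $\varepsilon=e$, and $e$ is a primitive idempotent. It defines a block of size $s=\rho(S)+2$.

We have seen that $e$ is the identity on $H^3(X)$. Lemma \ref{weights} and Proposition \ref{vanishing} also give $\nu=0$. By \eqref{odd}, every even class $W$ then acts on $H^3(X)$ as the scalar $T(W)/s$. Finally, the sizes of the remaining blocks add up to $\dim H-s=s$.
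\end{proof}

\section{Birational invariance}\label{invariance}

\begin{proposition}\label{birational}
Among smooth projective threefolds, the collection of sizes at least $3$ of blocks is a birational invariant. Among smooth projective fourfolds, the number of Prym blocks is a birational invariant.
\end{proposition}

\begin{proof}
By weak factorization \cite{AKMW}, two birational smooth projective $n$-folds are joined by a chain of smooth projective varieties. Each step is a blow-up or a blow-down with a smooth connected center of dimension at most $n-2$. By Theorem \ref{decomposition}, each step only adds or removes blocks of the center. By Lemma \ref{small}, these have size at most $2$ when $n=3$, and they are not Prym blocks when $n=4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{mmp} we may assume that $2K_S+\Delta$ is nef and $\Delta\neq\emptyset$, without changing the birational type of $X$ or the number $b_3(X)$. By Theorem \ref{nosplit}, $X$ has a block of size $\rho(S)+2\geq3$. The blocks of $\PP^3$ have size $1$, so Proposition \ref{birational} gives (1).

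If $b_3(X)\neq0$, then this block is a Prym block. By Theorem \ref{decomposition}(2), $X\times\PP^1$ also has a Prym block, while $\PP^4$ has none. This gives (2).
\end{proof}

The same argument shows that two birational standard conic bundles, both with $2K_S+\Delta$ nef, have bases of the same Picard number. Indeed, $\rho(S)+2$ is the largest size of a block.

\begin{proof}[Proof of Corollary \ref{criterion}]
If $X$ is rational, then $|2K_S+\Delta|=\emptyset$ by Theorem \ref{main}, and $J(X)$ is a product of Jacobians by \cite{CG}.

Conversely, suppose that $|2K_S+\Delta|=\emptyset$, and take $X'\to S'$ as in Proposition \ref{mmp}(2). We use the following known facts \cite{Isk}, \cite[section 10]{Sho}, \cite{Pro}. The threefold $X'$ is rational if $S'=\mathbb F_n$ and $\Delta'\cdot f\leq3$, or if $S'=\PP^2$ and $\deg\Delta'\leq4$. If $S'=\PP^2$ and $\deg\Delta'=5$, then $X'$ is rational exactly when $J(X')$ is a product of Jacobians. This last property is a birational invariant \cite{CG}, so the criterion follows. In the quintic case $b_3(X)=b_3(X')=10$, and so $p_a(\Delta)=6$ by Lemma \ref{topology}.
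\end{proof}

\begin{proof}[Proof of Proposition \ref{examples}]
On the Halphen surface we have $2K_S+\Delta\sim0$, so Theorem \ref{main}(1) applies.

The divisor $V$ is Fano, and it has Picard number $2$ by the Lefschetz theorem. Either projection to $\PP^2$ is therefore an extremal contraction, and it is a standard conic bundle by \cite{Mor}. Its discriminant is the determinant of a $3\times3$ matrix of quadrics, so it is a sextic. Again $2K_{\PP^2}+\Delta\sim0$, and now $b_3(V)=18$. Theorem \ref{main}(2) applies.
\end{proof}

\begin{remark}
We do not decide the rationality of $X\times\PP^1$ when $b_3(X)=0$, or that of $X\times\PP^m$ for $m\geq2$. In the latter case the centers in a weak factorization may be threefolds, and threefolds can have Prym blocks. The assumption $\dim S=2$ is also essential to our proof of Theorem \ref{nosplit}. It ensures that the factor defined by $e$ is spanned by classes from the base, and these are the directions in which Lemma \ref{slice} gives polynomial dependence.
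\end{remark}

\end{document}
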